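\documentclass[journal,onecolumn,12pt]{IEEEtran}

\usepackage{cite}
\usepackage{amsmath,amssymb}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newcommand{\F}{\mathbb{F}}

\begin{document}

\title{Explicit Interleavers with Almost Polynomial Distance and Unbalanced Expanders of Constant Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Random interleavers give a multiple turbo code of information length $N$ a minimum distance polynomial in $N$, whereas the distances proved for explicit interleavers have been logarithmic. An explicit construction based on partitions of an affine space into lines is presented. For every $\epsilon>0$, every recursive constituent encoder and every sufficiently large $N$, it attains minimum distance $2^{(\log N)^{1-\epsilon}}$ with $O(1/\epsilon)$ branches. Each interleaver address is computed in time polynomial in $\log N$. The same geometry yields explicit lossless expanders of constant left degree with $N$ left vertices and about $N/2^{(\log N)^{1-\epsilon}}$ right vertices, in which all sets of up to $N^{1-o(1)}$ left vertices expand. In earlier explicit lossless expanders for sets of this size, the degree grows with the imbalance. Polynomial distance and polynomial imbalance are not reached.
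\end{abstract}

\section{Introduction}

Much of the work on turbo codes~\cite{berrou} has sought interleavers that have a short description and behave like random ones~\cite{dolinar,crozier,sun,tak}. Takeshita~\cite{tak} studied permutation polynomial interleavers through the geometry of their graphs. With two constituent encoders, no interleaver gives more than logarithmic minimum distance~\cite{breiling}. He therefore closed by proposing the rigorous algebraic design of multiple turbo codes~\cite{divsalar} with a better asymptotic distance. We take up that problem with a different class of algebraic interleavers and obtain:
\begin{itemize}
\item Explicit multiple turbo codes of constant rate and minimum distance $2^{(\log N)^{1-\epsilon}}$ (Theorem~\ref{th:turbo}).
\item Explicit lossless expanders of constant degree and imbalance $2^{(\log N)^{1-\epsilon}}$, for sets of size up to $N^{1-o(1)}$ (Theorem~\ref{th:expander}).
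\end{itemize}
Logarithms are to base two throughout.

\subsection{Interleavers and Multiple Turbo Codes}

A multiple turbo code with $q$ branches is defined by $q$ permutations of $\{0,\ldots,N-1\}$ and a binary rate-one recursive convolutional encoder. A codeword consists of the $N$ information bits and the encodings of their $q$ permuted copies. The nominal rate is $1/(q+1)$.

For fixed $q\geq3$, Kahale and Urbanke~\cite{ku} showed that random interleavers give minimum distance $N^{1-2/q-o(1)}$. Bazzi, Mahdian and Spielman~\cite{bms} proved sublinear upper bounds valid for all interleavers. He \emph{et al.}~\cite{he} analyzed joint interleaver designs, including the behavior of linear interleavers on inputs of low weight.

A bound on the minimum distance must cover inputs of every weight. The published deterministic constructions known to us that do so give logarithmic distance, for turbo codes~\cite{tlz} and for repeat-accumulate codes~\cite{gm}.

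\subsection{The Relationship between Distance and Expansion}
\label{sec:relation}

Suppose that the constituent encoder is the accumulator $1/(1+X)$ and that the code has distance $d_{\min}$. Cut each permuted copy of the input into blocks of length $J$, and let $H$ be the matrix that computes the parities of all blocks. It has $N$ columns of weight $q$ and $q\lceil N/J\rceil$ rows.

On an input in the kernel of $H$, every accumulator returns to zero at the end of every block. Such an input of weight $w$ produces a codeword of weight at most $(qJ+1)w$. Hence $H$ is a parity-check matrix of distance at least $d_{\min}/(qJ+1)$. Taking $J$ near $\sqrt{d_{\min}}$, we see that good interleavers contain a matrix with constant column weight, large distance, and far fewer rows than columns.

The standard source of sparse parity-check matrices is lossless expanders~\cite{ss}. Explicit ones of constant degree are known when the \emph{imbalance}, the ratio of left to right vertices, is constant~\cite{crvw,gol,crt,hlmrz}. Their degree grows with the imbalance. For imbalance $2^\Delta$, the fully explicit graphs of Capalbo \emph{et al.}~\cite{crvw} have degree $2^{O(\log^3\Delta)}$. Those of Guruswami, Umans and Vadhan~\cite{guv} allow any imbalance, with degree polylogarithmic in $N$. For constant degree and polynomial imbalance, Applebaum and Kachlon~\cite{ak} gave a randomized construction with negligible error, and an explicit one is an open problem.

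The other standard source is graphs of large girth~\cite{tanner,margulis}. Row weight $J$ limits the girth to $O(\log N/\log J)$, so the tree bound certifies distance at most $2^{O(\log N/\log J)}$. For turbo codes this must be balanced against $J$, and the method stops at $2^{O(\sqrt{\log N})}$.

\subsection{The Idea of the Construction}

Information bits are placed at the points of an affine space over a large field. Each interleaver reads the space along a partition into lines. Roughly, an input can produce a light codeword only if no line contains exactly one point of its support. We force such a support to be large by alternating two steps.

In a \emph{growth} step, a short group of coordinates selects the direction in which a long group moves. If the short group takes many values, a girth argument shows that the long one takes far more. In a \emph{compression} step, functions of the long group serve as slopes for shorter groups. A small set determines few slopes, so some of the gain passes to a new short group, and the girth argument can be applied again. The key point is that a constant number of partitions carries out all the compression steps at once.

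Several ingredients are borrowed. Growth is a free-product argument of the kind used by Margulis~\cite{margulis}. The slopes come from folded Reed--Solomon codes~\cite{gr} in Section~\ref{sec:rulings}, and from the incidence condenser of Zuckerman~\cite{zuck}, which builds on~\cite{bkssw}, in Section~\ref{sec:expander}. Compression plays the role of a merger in the theory of extractors~\cite{dw}. The last part of the expander construction combines a spectral expander with a local graph, as in~\cite{gol,crt}.

Section~\ref{sec:lines} turns partitions into lines into interleavers of any large length. Section~\ref{sec:rulings} constructs the partitions and proves the distance bound. Section~\ref{sec:expander} gives the expanders, and Section~\ref{sec:conclusions} records what remains open. Three longer proofs are in the appendices.

\section{Interleavers from Partitions into Lines}
\label{sec:lines}

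This section reduces the design of interleavers to a geometric problem that does not involve the constituent encoder.

\subsection{Rulings and Stopping Sets}

Let $\F$ be the field with $Q=2^t$ elements, which can be constructed in time polynomial in $t$~\cite{shoup}. We identify its elements with $t$-bit strings and with the integers $0,\ldots,Q-1$. The first coordinate $\tau$ of a point of $\F^m$ is called its \emph{clock}.

\begin{definition}
A \emph{ruling} of $\F^m$ is a map $\xi:\F^m\to\F^m$ whose first coordinate is always $1$ and which satisfies
\[
\xi(x+a\xi(x))=\xi(x)\qquad\text{for all }x\in\F^m,\ a\in\F .
\]
Its \emph{lines} are the sets $\{x+a\xi(x):a\in\F\}$.
\end{definition}

The lines of a ruling partition $\F^m$, and each has exactly one point with any given clock. They need not be parallel.

\begin{definition}
A set $S\subseteq\F^m$ is \emph{closed} under a ruling if no line of the ruling contains exactly one point of $S$. A \emph{stopping set} of a collection of rulings is a nonempty set closed under all of them.
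\end{definition}

These are the usual stopping sets~\cite{di} of the point-line incidence matrix.

\subsection{The Weight Produced by an Isolated Input Bit}

Let the constituent encoder have transfer function $P_1(X)/P_0(X)$, where $P_0$ and $P_1$ are coprime binary polynomials of degree at most $\nu$, with $P_0(0)=1$ and $\deg P_0\geq1$. We use only the fact that the input $(x_k)$ and the output $(p_k)$ satisfy
\begin{equation}
\sum_{i=0}^{\nu}P_{0,i}\,p_{k-i}=\sum_{i=0}^{\nu}P_{1,i}\,x_{k-i},\qquad \nu\leq k<N .
\label{eq:recursion}
\end{equation}
This holds for every initial state, so the results apply to truncated, terminated and tail-biting encoders.

\begin{proposition}
Suppose that $R\leq j\leq N-1-R$, that $x_j=1$, and that $x_k=0$ for $0<|k-j|\leq R$. Then the output has weight at least $\lfloor R/\nu\rfloor$.
\label{prop:isolated}
\end{proposition}

\begin{IEEEproof}
Otherwise each of the intervals $[j-R,j-1]$ and $[j+1,j+R]$ contains $\nu$ consecutive zeros of the output. Let these runs end at $k_1<j$ and $k_2\geq j+\nu$, and put $\tilde p=\sum_{k_1<k\leq k_2}p_kX^k$. Both $P_0\tilde p$ and $X^jP_1$ have all their exponents in $(k_1,k_2]$, where their coefficients agree by~(\ref{eq:recursion}). Thus $P_0$ divides $X^jP_1$, which is impossible.
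\end{IEEEproof}

\subsection{The Interleavers}

Fix $r$ rulings of $\F^m$, with $t\geq4$, and a length $N\geq Q^m$. Put $C=\lfloor N/Q^m\rfloor+1$ and $M=CQ^{m-1}$. Then $QM/2\leq N<QM$, so
\[
N=LM+\rho,\qquad Q/2\leq L<Q,\quad 0\leq\rho<M .
\]

Take $C$ disjoint copies of $\F^m$. For $0\leq\tau<Q$ and $0\leq\lambda<M$, identify the index $\tau M+\lambda$ with the point of copy $\lfloor\lambda/Q^{m-1}\rfloor$ whose clock is $\tau$ and whose other coordinates are the base-$Q$ digits of $\lambda\bmod Q^{m-1}$. Label each line by the value $\lambda$ of its point with clock $L$. The points of line $\lambda$ with index below $N$ are then those with clocks $0,\ldots,L_\lambda-1$, where $L_\lambda=L+1$ if $\lambda<\rho$ and $L_\lambda=L$ otherwise.

Each ruling gives two interleavers. If the index $x<N$ has clock $\tau$ and lies on line $\lambda$ of ruling $i$, they send it to the positions
\begin{equation}
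\pi_{i,p}(x)=\lambda L+\min\{\lambda,\rho\}+\big((\tau+p\lfloor L/2\rfloor)\bmod L_\lambda\big),\qquad p=0,1 .
\label{eq:interleaver}
\end{equation}
Thus each line fills one block of consecutive positions, and the second interleaver rotates every block by about half its length. Evaluating $\pi_{i,p}$ or its inverse takes one evaluation of the ruling and some arithmetic.

\begin{theorem}
If every stopping set of the $r$ rulings has at least $K$ points, then the multiple turbo code with the $2r$ interleavers~(\ref{eq:interleaver}) has
\[
d_{\min}\geq\min\{K,\lfloor Q/(16\nu)\rfloor\}.
\]
\label{th:reduction}
\end{theorem}

\begin{IEEEproof}
The code is systematic, so it suffices to consider a nonzero input of weight less than $K$. Its support meets some copy of $\F^m$ in a nonempty set that is not a stopping set. Hence some point of the support, with clock $\tau$, is alone on its line $\lambda$ of some ruling $i$.

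Put $R=Q/16$, so that $L\geq8R$. If $R\leq\tau\leq L_\lambda-1-R$, take $p=0$. Otherwise take $p=1$, which gives the point an offset between $\lfloor L/2\rfloor-R$ and $\lfloor L/2\rfloor+R-1$ within its block. In both cases the block extends at least $R$ positions to either side of the point and contains no other one. Proposition~\ref{prop:isolated} applies to the branch $\pi_{i,p}$.
\end{IEEEproof}

The same bound, with $\nu=1$, holds for the repeat-accumulate code~\cite{djm} that feeds the $2r$ permuted copies in succession to one accumulator. Light inputs are treated as above. For the others, the output of an accumulator has at least half the weight of its input.

\section{Rulings without Small Stopping Sets}
\label{sec:rulings}

We describe growth and compression separately, combine them, and then choose the parameters.

\subsection{Growth}

Identify $\F^2$ with the quadratic extension $\mathbb E$ of $\F$. For $h\geq1$, let $\mathcal G$ be the multiplicative group of matrices
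\[
I+A_1X+\cdots+A_{2h}X^{2h}\pmod{X^{2h+1}},\qquad A_i\in\mathbb E^{2\times2}.
\]
The entries of the $A_i$ identify $\mathcal G$ with $\F^{16h}$. For $y\in\mathbb E$ put
\[
M_y=\begin{pmatrix}1\\ y\end{pmatrix}\begin{pmatrix}y&1\end{pmatrix}.
\]
The characteristic is two, so $M_y^2=0$. Moreover,
\begin{equation}
M_{y_1}\cdots M_{y_k}=\prod_{i=1}^{k-1}(y_i+y_{i+1})\cdot
\begin{pmatrix}1\\ y_1\end{pmatrix}\begin{pmatrix}y_k&1\end{pmatrix},
\label{eq:product}
\end{equation}
which is nonzero whenever consecutive $y_i$ are distinct.

\begin{proposition}
Let $T\subseteq\mathcal G$ be nonempty and let $k\geq1$ be an integer. Suppose that for every $w\in T$ there are more than $2^k$ labels $y\in\mathbb E$ such that $w(I+aXM_y)\in T$ for some nonzero $a\in\F$. Then $|T|\geq2^{hk}$.
\label{prop:growth}
\end{proposition}

\begin{IEEEproof}
Fix one such $a$ for each available pair $(w,y)$. From a fixed element of $T$ there are at least $2^{hk}$ walks of $h$ steps in $T$ in which consecutive labels differ.

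Suppose that two of them have the same end. Cancel their common initial part, and follow one remainder backwards and the other forwards. Each factor $I+aXM_y$ is its own inverse, so we obtain
\[
\prod_{i=1}^{l}(I+a_iXM_{y_i})=I,\qquad 2\leq l\leq2h,
\]
with all $a_i\neq0$ and consecutive $y_i$ distinct. By~(\ref{eq:product}) the coefficient of $X^l$ on the left is nonzero, a contradiction.
\end{IEEEproof}

\subsection{Compression}

\begin{definition}
Let $d_0,\ldots,d_e$ be positive integers with $e\geq1$ and $d_e=1$. A \emph{$c$-fold compressor} is a collection of maps
\[
\varphi_{s,i}:\F^{d_{s-1}}\to\F^{d_s},\qquad 1\leq s\leq e,\quad 1\leq i\leq c .
\]
Sets $U\subseteq\F$ and $Z_s\subseteq\F^{d_s}$, $0\leq s\leq e$, are \emph{compatible} with it if, for all $s$ and $i$,
\begin{equation}
\varphi_{s,i}(Z_{s-1})\subseteq
\left\{\frac{z'-z}{u'-u}\;:\;z,z'\in Z_s,\ u,u'\in U,\ u\neq u'\right\}.
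\label{eq:slopes}
\end{equation}
Let $1\leq k_-\leq k_+$ be integers. The compressor has \emph{exponent $\theta$ on $[k_-,k_+]$} if, for every integer $k$ in this interval, compatible sets with $|U|,|Z_e|\leq2^k$ satisfy $|Z_0|\leq2^{\theta k}$.
\end{definition}

The right side of~(\ref{eq:slopes}) has at most $|Z_s|^2|U|^2$ elements. We need compressors whose exponent is much smaller than $d_0$.

\begin{proposition}
Let $t$ be sufficiently large, let $e\geq5$ satisfy $4^e\leq t$, and put $\eta=\lceil2\log t\rceil+1$ and $\sigma=\lfloor t/\eta\rfloor$. There is a $4$-fold compressor with $d_0=4^e/32$ and $d_s=4^{e-s}$ for $s\geq1$ that has exponent $3\eta2^e$ on $[1,\lfloor\sigma/(6\cdot2^e)\rfloor]$. Its maps are computable in time polynomial in $t$.
\label{prop:frs}
\end{proposition}

\begin{IEEEproof}
The proof is given in Appendix~\ref{app:frs}.
\end{IEEEproof}

\subsection{The Rulings}
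\label{sec:construction}

Fix a $c$-fold compressor with $d_0\geq16$ and a number of levels $B\geq1$, and put $h=\lfloor d_0/16\rfloor$. A point has three scalar coordinates $\tau,u,v$ and, for each level $1\leq j\leq B$, the coordinates
\[
w_j\in\mathcal G,\qquad z_{j,s}\in\F^{d_s}\quad(1\leq s\leq e).
\]
The dimension is therefore
\begin{equation}
m\leq3+B(d_0+\cdots+d_e).
\label{eq:dimension}
\end{equation}
Write $z_{j,0}\in\F^{d_0}$ for $w_j$ padded with zeros, and define the labels
\[
y_0=(u,v),\qquad y_j=(u,z_{j,e})\quad(1\leq j\leq B),
\]
regarded as elements of $\mathbb E$. We specify $B+2c$ rulings by the effect of a move with parameter $a\in\F$. Coordinates not mentioned stay fixed.

\subsubsection{Growth rulings}
For $1\leq j\leq B$, the ruling $G_j$ makes the move
\[
\tau\mapsto\tau+a,\qquad w_j\mapsto w_j(I+aXM_{y_{j-1}}).
\]
The move does not change $y_{j-1}$. Since $M_y^2=0$, it does not change the direction $w_jXM_{y_{j-1}}$ either. So $G_j$ is a ruling.

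\subsubsection{Compression rulings}
For $1\leq i\leq c$ and $p\in\{0,1\}$, the ruling $C_{i,p}$ makes the move
\begin{gather*}
\tau\mapsto\tau+a,\qquad u\mapsto u+a,\qquad v\mapsto v+pa,\\
z_{j,s}\mapsto z_{j,s}+a\,\varphi_{s,i}(z_{j,s-1})\qquad\text{for all $j$ and all $s\geq1$ with }s\equiv p\pmod 2 .
\end{gather*}
The direction depends only on the $w_j$ and on the $z_{j,s}$ of the other parity, and these do not move. So $C_{i,p}$ is a ruling.

\begin{theorem}
Suppose that the compressor has exponent $\theta$ on $[k_-,k_+]$, and let $g\geq k_-$ be an integer with $g\theta<h$. Put $k_j=\min\{g^j,k_+\}$. Then every stopping set $S$ of the $B+2c$ rulings satisfies
\[
|y_B(S)|>2^{k_B}\qquad\text{and}\qquad|S|\geq2^{hk_{B-1}} .
\]
\label{th:core}
\end{theorem}

\begin{IEEEproof}
Call a nonempty set \emph{$j$-closed} if it is closed under $G_1,\ldots,G_j$ and all compression rulings. We prove by induction that a $j$-closed set $S$ has $|y_j(S)|>2^{k_j}$.

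For $j=0$, take a point of $S$ and its partners in $S$ on the lines of $C_{1,0}$ and $C_{1,1}$. Their labels $y_0$ are $(u,v)$, $(u+a,v)$ and $(u+a',v+a')$, with $a,a'\neq0$. These three are distinct, and $k_0=1$.

Let $j\geq1$, and fix $w\in w_j(S)$. Only $G_j$ moves $w_j$, so the slice of $S$ on which $w_j=w$ is $(j-1)$-closed. By induction, $y_{j-1}$ takes more than $2^{k_{j-1}}$ values on this slice. For each such value $y$, closure of $S$ under $G_j$ gives an $a\neq0$ with $w(I+aXM_y)\in w_j(S)$. Proposition~\ref{prop:growth} yields
\begin{equation}
|w_j(S)|\geq2^{hk_{j-1}} .
\label{eq:grown}
\end{equation}

Next put $U=u(S)$ and $Z_s=z_{j,s}(S)$. Given $x\in S$ and indices $s,i$, let $x'\neq x$ be a point of $S$ on the same line of $C_{i,p}$, where $p\equiv s\pmod2$. Then
\[
\varphi_{s,i}(z_{j,s-1}(x))=\frac{z_{j,s}(x')-z_{j,s}(x)}{u(x')-u(x)},
\]
so these sets are compatible with the compressor. If $|y_j(S)|\leq2^{k_j}$, then $|U|,|Z_e|\leq2^{k_j}$. Since $k_-\leq k_j\leq k_+$ and $k_j\leq gk_{j-1}$, we would have
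\[
|w_j(S)|=|Z_0|\leq2^{\theta k_j}<2^{hk_{j-1}},
\]
contrary to~(\ref{eq:grown}). This completes the induction. A stopping set is $B$-closed, and the bound on $|S|$ follows from~(\ref{eq:grown}) with $j=B$.
\end{IEEEproof}

Until $k_+$ is reached, each additional ruling thus multiplies the logarithm of the bound on $|S|$ by $g$. We will make $g$ a power of $t$.

\subsection{The Minimum Distance}

\begin{theorem}
Let $q\geq20$ be even and let $0<\alpha<1-4/(q-10)$. For every recursive constituent encoder and every sufficiently large $N$, there are $q$ interleavers of length $N$ for which the multiple turbo code has
\[
d_{\min}\geq2^{(\log N)^{\alpha}} .
\]
The interleavers depend only on $N$, $q$ and $\alpha$. A deterministic algorithm computes any value of any of them, or of its inverse, in time polynomial in $\log N$.
\label{th:turbo}
\end{theorem}

\begin{IEEEproof}
Put $B=q/2-8\geq2$, so that $\alpha<(B+1)/(B+3)$. By increasing $\alpha$ slightly we may assume that it is rational. Choose a rational $\beta$ with
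\[
\frac{2}{B+1}<\beta<1,\qquad\alpha(1+\beta)<1 .
\]
Let $t=\lceil2\lceil\log N\rceil^\alpha\rceil$, let $e$ be the largest integer with $4^e\leq t^\beta$, and take the compressor of Proposition~\ref{prop:frs}. It gives $B+8=q/2$ rulings. With $g=\lceil h/\theta\rceil-1$ we have
\[
h=t^{\beta+o(1)},\qquad\theta=t^{\beta/2+o(1)},\qquad g=t^{\beta/2+o(1)},\qquad k_+=t^{1-\beta/2+o(1)} .
\]
Hence, for large $N$,
\[
hk_{B-1}=\min\big\{t^{\beta(B+1)/2+o(1)},\;t^{1+\beta/2+o(1)}\big\}\geq t,
\]
and by Theorem~\ref{th:core} every stopping set has at least $2^t$ points.

By~(\ref{eq:dimension}), $mt=O(t^{1+\beta})=o(\log N)$, so $Q^m\leq N$. Theorem~\ref{th:reduction} gives
\[
d_{\min}\geq\lfloor2^t/(16\nu)\rfloor\geq2^{t/2}\geq2^{(\log N)^\alpha}.
\]
The rulings are computable in time polynomial in $t$, which gives the running time.
\end{IEEEproof}

Some values of the exponent are listed in Table~\ref{tab:exponents}. All exceed the exponent $1/2$ at which the girth method stops.

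\begin{table}[htbp]
\centering
\caption{Exponents $\alpha$ Allowed by Theorem~\ref{th:turbo}}
\begin{tabular}{|l|c|c|c|c|c|}\hline
Branches $q$ & 20 & 30 & 50 & 90 & 410\\ \hline
Any $\alpha$ below & 0.6 & 0.8 & 0.9 & 0.95 & 0.99\\ \hline
\end{tabular}
\label{tab:exponents}
\end{table}

\section{Lossless Expanders of Constant Degree}
\label{sec:expander}

The rulings above guarantee one unique neighbor for each small set. This section strengthens that to lossless expansion of sets of nearly linear size. We first need a compressor for which $k_+$ is a constant fraction of $t$.

\subsection{A Compressor from an Incidence Bound}

We use the following case of a theorem of Stevens and de Zeeuw~\cite[Theorem~3]{sdz}: there is an absolute constant $C_0$ such that, for every prime $p$ and every $M\leq p^{4/3}$, any $M$ points and $M$ lines in $\F_p^2$ have at most $C_0M^{22/15}$ incidences. The next proposition is the condenser of~\cite{zuck} in the form that we need.

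\begin{proposition}
There is an absolute integer constant $\kappa\geq1$ such that, for every $\Lambda\geq1$, there are integers $b\geq\Lambda$ and $c$ with the following property. For every $\ell\geq\kappa$ there are maps $\psi_1,\ldots,\psi_c:\{0,1\}^{b\ell}\to\{0,1\}^{\ell}$ such that, for every set $T$ and every real $k$ with $\kappa\leq k\leq0.6\ell$,
\[
\max_i|\psi_i(T)|\leq2^k\quad\Longrightarrow\quad|T|\leq2^{bk/\Lambda}.
\]
Given a constant number of primes of $O(\ell)$ bits, the maps are computable in time polynomial in $\ell$.
\label{prop:condenser}
\end{proposition}

\begin{IEEEproof}
The proof is given in Appendix~\ref{app:condenser}.
\end{IEEEproof}

\begin{proposition}
For every $\beta>0$ there are constants $r$ and $c'$ such that, for all sufficiently large $t$, there are $r$ rulings of $\F^m$ with $m=O(t^\beta)$, an even integer $\ell=\Theta(t)$, and maps $p_1,\ldots,p_{c'}:\F^m\to\{0,1\}^\ell$ with the following property. On every stopping set, some $p_i$ takes more than $2^{0.6\ell}$ values.
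\label{prop:probes}
\end{proposition}

\begin{IEEEproof}
Take $b$ and $c$ from Proposition~\ref{prop:condenser} with $\Lambda=8$. Put $d_s=b^{e-s}$, and let $\varphi_{s,1},\ldots,\varphi_{s,c}$ be the maps with output length $td_s$.

This compressor has exponent $\theta=(b/2)^e$ on $[\kappa,\lfloor t/8\rfloor]$. To see this, take compatible sets with $|U|,|Z_e|\leq2^k$, and suppose that $\log|Z_s|\leq(b/2)^{e-s}k$, as is true for $s=e$. By~(\ref{eq:slopes}), every $\varphi_{s,i}(Z_{s-1})$ has at most $2^{k'}$ elements, where $k'=4(b/2)^{e-s}k$. Since $\kappa\leq k'\leq0.6\,td_s$, we get $\log|Z_{s-1}|\leq bk'/8=(b/2)^{e-s+1}k$. Downward induction gives the claim.

Choose an integer $B\geq(\log b)/\beta$, and put $e=6+\lceil(\log t)/B\rceil$ and $g=2^{e-6}$. Then $g\theta=b^e/64<h$ and $g^B\geq t$, and $g\geq\kappa$ for large $t$. By~(\ref{eq:dimension}), $m=O(b^e)=O(t^\beta)$. Theorem~\ref{th:core} shows that $y_B$ takes more than $2^{\lfloor t/8\rfloor}$ values on every stopping set of the $r=B+2c$ rulings.

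Finally, take $b'$, $c'$ and the maps $\psi_i$ from Proposition~\ref{prop:condenser} with $\Lambda=20$ and $\ell=2\lceil t/b'\rceil$. Pad $y_B$ to $b'\ell$ bits and put $p_i=\psi_i\circ y_B$. If every $p_i$ takes at most $2^{0.6\ell}$ values on a nonempty set $S$, then $\log|y_B(S)|\leq0.03\,b'\ell\leq\lfloor t/8\rfloor$ for large $t$. So $S$ is not a stopping set.
\end{IEEEproof}

\subsection{The Expanders}

\begin{theorem}
For every $0<\epsilon<1$ there are constants $D$ and $n_0$ with the following property. Let $n\geq n_0$ and $\Delta$ be integers with $\Delta\geq(\log n)^2$ and $\Delta^{1+\epsilon}\leq n$. There is a bipartite graph with $2^n$ left vertices, at most $2^{n-\Delta}$ right vertices and left degree $D$, in which every left set $S$ with
\[
|S|\leq2^{\,n-\Delta^{1+\epsilon}}
\]
has at least $(1-\epsilon)D|S|$ neighbors. After a deterministic precomputation of $O(\log n)$ primes in time $2^{o(n)}$, each neighbor of a left vertex is computable in time polynomial in $n$.
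\label{th:expander}
\end{theorem}

\begin{IEEEproof}
The proof is given in Appendix~\ref{app:expander}.
\end{IEEEproof}

With $N=2^n$ and $\Delta=\lceil n^{1-\epsilon}\rceil$, the imbalance is at least $2^{(\log N)^{1-\epsilon}}$ and all sets of size up to $N^{1-o(1)}$ expand. For $\epsilon<1/2$, every nonempty such set has a unique neighbor. The graph then defines an explicit binary code with parity-check columns of constant weight, rate at least $1-2^{-(\log N)^{1-\epsilon}}$, and minimum distance $N^{1-o(1)}$.

\section{Conclusions}
\label{sec:conclusions}

A constant number of partitions of an affine space into lines can apply the girth argument several times in succession. This gives explicit multiple turbo codes of minimum distance $2^{(\log N)^{1-\epsilon}}$, and explicit lossless expanders of constant degree whose imbalance has the same form.

The results are asymptotic. The lengths at which they take effect, and the degree in Theorem~\ref{th:expander}, are far beyond practical values, and we make no claim about error rates under iterative decoding. The distance also falls short of the polynomial growth given by random interleavers. By Section~\ref{sec:relation}, closing that gap for accumulators would produce explicit parity-check matrices with constant column weight, polynomial imbalance and polynomial distance. It also remains open whether three branches, or permutation polynomials of bounded degree over $\mathbb Z_N$ as envisaged in~\cite{tak}, can attain the distance of Theorem~\ref{th:turbo}.

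\appendices

\section{Proof of Proposition~\ref{prop:frs}}
\label{app:frs}

Let $\mathbb K$ be the field with $P=2^\eta>t^2$ elements, and let $\gamma$ be a primitive element, found by exhaustive search. Put $J=4^e=32d_0$. Since $2\sigma\eta\geq t$, the elements of $\F^{d_0}$ can be identified with distinct polynomials $f\in\mathbb K[X]$ of degree less than $n_1=2d_0\sigma$. The folded Reed--Solomon codeword of $f$ has the $J$ symbols
\[
\big(f(\gamma^{j\sigma}),f(\gamma^{j\sigma+1}),\ldots,f(\gamma^{j\sigma+\sigma-1})\big),\qquad0\leq j<J .
\]
The evaluation points are distinct because $J\sigma\leq t^2<P$. Each symbol has at most $t$ bits, so we regard the codeword as a vector in $\F^J$.

\emph{Claim.} Let $l$ be an integer with $1\leq l\leq\sigma/2$. If every symbol takes at most $2^l$ values as $f$ ranges over a set $T$, then $|T|\leq2^{\eta l}$.

This is the list-recovery argument of Guruswami and Rudra~\cite{gr}, which we repeat with our parameters. Consider the exponents $i=j\sigma+i'$ with $0\leq j<J$ and $0\leq i'\leq\sigma-l$. Their number $n_2=J(\sigma-l+1)$ is even and at least $8n_1$. For these $i$ and for $f\in T$, there are at most $2^ln_2$ points
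\[
\big(\gamma^i,f(\gamma^i),\ldots,f(\gamma^{i+l-1})\big)\in\mathbb K^{l+1}.
\]
Vanishing with multiplicity $l$ at all of them imposes at most
\[
2^ln_2\binom{2l}{l+1}\leq\frac{ln_2}{2}\,2^l\binom{2l}{l}<\frac{ln_2}{2}\binom{5l}{l}
\]
linear conditions. The last inequality holds because $(4l+a)/(l+a)>2$ for $1\leq a\leq l$. The right side counts the monomials in $X,Y_0,\ldots,Y_{l-1}$ of degree less than $ln_2/2$ in $X$ and of total degree at most $4l$ in the $Y$ variables. Hence some nonzero polynomial $H$ with these degree bounds meets all the conditions.

For $f\in T$, the polynomial $H(X,f(X),f(\gamma X),\ldots,f(\gamma^{l-1}X))$ has degree less than $ln_2/2+4ln_1\leq ln_2$. It has $n_2$ roots of multiplicity at least $l$, so it is zero.

The polynomial $E(X)=X^{P-1}-\gamma$ is irreducible over $\mathbb K$, and $f(\gamma X)\equiv f(X)^P\pmod{E}$~\cite{gr}. Divide $H$ by the largest power of $E$ that divides it, and reduce modulo $E$. This gives a nonzero polynomial $\bar H(Y_0,\ldots,Y_{l-1})$ over the field $\mathbb K[X]/(E)$. The residue of every $f\in T$ is a root of
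\[
\bar H\big(Y,Y^P,\ldots,Y^{P^{l-1}}\big).
\]
Since $4l<P$, this polynomial is nonzero and has degree less than $P^l$. Distinct $f$ have distinct residues because $n_1\leq P-1$. The claim follows.

Now let $\varphi_{1,i}$ return the $i$-th quarter of the codeword of its argument. For $s\geq2$, let $\varphi_{s,i}$ return the $i$-th quarter of its argument.

Take compatible sets with $|U|,|Z_e|\leq2^k$, and put $l_s=(3\cdot2^{e-s}-2)k$. Thus $l_e=k$ and $l_{s-1}=2l_s+2k$. Reading~(\ref{eq:slopes}) one coordinate at a time shows, by downward induction, that every coordinate takes at most $2^{l_s}$ values on $Z_s$ for $s\geq1$. One further step shows that every codeword symbol takes at most $2^{l_0}$ values on $Z_0$. For $k$ in the stated range, the claim applies with $l=3\cdot2^ek$ and gives $|Z_0|\leq2^{3\eta2^ek}$.

\section{Proof of Proposition~\ref{prop:condenser}}
\label{app:condenser}

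We first construct two maps from $\lceil1.49\ell\rceil$ bits to $\ell$ bits. Let $p$ be a prime with $2^{\lfloor\ell/2\rfloor-1}<p<2^{\lfloor\ell/2\rfloor}$. If $\kappa$ is large enough and $\ell\geq\kappa$, then strings of $\lceil1.49\ell\rceil$ bits embed in $\F_p^3$, the plane $\F_p^2$ embeds in $\{0,1\}^\ell$, and $2^{0.6\ell}\leq p^{4/3}$. The two maps are
\[
(x_1,x_2,x_3)\mapsto(x_1,x_2),\qquad(x_1,x_2,x_3)\mapsto(x_3,\,x_1x_3+x_2).
\]
They name the line $Y=x_1X+x_2$ and a point on it, and together they determine the argument.

Suppose that both images of $T$ have at most $2^k$ elements, where $\kappa\leq k\leq0.6\ell$. Enlarge them to $\lfloor2^k\rfloor$ lines and $\lfloor2^k\rfloor$ points. The incidence bound gives
\[
|T|\leq C_02^{22k/15}\leq2^{1.47k},
\]
again provided that $\kappa$ is large enough.

Put $\ell_0=\ell$ and $\ell_{i+1}=\lceil1.49\ell_i\rceil$. Choosing one of the two maps at each of $j$ stages gives $c=2^j$ compositions from $\ell_j$ bits to $\ell$ bits. Suppose that all their images of $T$ have at most $2^k$ elements. Since $1.47^ik\leq0.6\ell_i$, induction on $i$ shows that all intermediate images in $\{0,1\}^{\ell_i}$ have at most $2^{1.47^ik}$ elements. In particular, $|T|\leq2^{1.47^jk}$. Choose $j$ so that $b=\lfloor1.49^j\rfloor\geq1.47^j\Lambda$, and pad inputs of $b\ell$ bits to $\ell_j$ bits.

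\section{Proof of Theorem~\ref{th:expander}}
\label{app:expander}

\subsection{The Graph}

Apply Proposition~\ref{prop:probes} with $\beta=\epsilon/2$ and $t=4\Delta$. Choose a constant $A$ with $(1-1/r)^A\leq\epsilon/3$, and put $V=(\F^m)^A$. For large $n$,
\begin{equation}
Amt+2\ell\leq\Delta^{1+\epsilon}\leq n .
\label{eq:room}
\end{equation}

Let $\mathbb L$ be the field with $2^{\ell/2}$ elements. Applying the $c'$ maps of Proposition~\ref{prop:probes} to each of the $A$ factors gives $J=Ac'$ maps $\bar p_1,\ldots,\bar p_J:V\to\mathbb L^2$. Put $n'=\lfloor2(n-Amt)/\ell\rfloor$ and $W=\mathbb L^{n'}$, and define
\[
\omega:\mathbb L^2\to W,\qquad\omega(a,y)=a\,(1,y,\ldots,y^{n'-1}).
\]
This is a form of the small-bias construction of~\cite{aghp}. Fix a set $\Gamma\subseteq\mathbb L$ of size $\lceil3J/\epsilon\rceil$ and a set $\Sigma\subseteq\F_{2^{t/2}}$ of size $\lceil3A/\epsilon\rceil$.

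Let $\xi_1,\ldots,\xi_r$ be the rulings. For $\mathbf i\in\{1,\ldots,r\}^A$, the map
\[
v=(v_1,\ldots,v_A)\mapsto(\xi_{i_1}(v_1),\ldots,\xi_{i_A}(v_A))
\]
is a ruling of $V$, whose lines we call $\mathbf i$-lines. The projection to the $j$-th factor maps an $\mathbf i$-line bijectively onto a line of $\xi_{i_j}$. Split the clock of $v_1$ into two halves $\tau',\tau''\in\F_{2^{t/2}}$.

The left vertices are the pairs $(v,x)\in V\times W$. Each has one neighbor for every \emph{seed}
\[
(\boldsymbol\gamma,\mathbf i,\delta)\in\Gamma^J\times\{1,\ldots,r\}^A\times\Sigma .
\]
The number $D$ of seeds depends only on $\epsilon$. The neighbor consists of the seed and the following three items:
\begin{itemize}
\item the \emph{cloud} $x+\sum_{\mu=1}^J\gamma_\mu\,\omega(\bar p_\mu(v))\in W$;
\item the $\mathbf i$-line through $v$;
\item the element $\tau'+\delta\tau''$.
\end{itemize}
There are at most $D|V||W|2^{-t/2}\leq|V||W|2^{-\Delta}$ right vertices.

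We will show that all left sets of size at most $K=|W|/2^\ell$ expand. By~(\ref{eq:room}), $K\geq2^{n-\Delta^{1+\epsilon}}$. The number $|V||W|$ divides $2^n$, and taking disjoint copies of the graph brings the left side to exactly $2^n$ vertices without affecting the expansion or the imbalance.

The construction uses $O(\log n)$ primes, each of $O(\Delta^{1+\epsilon/2})=o(n)$ bits. Exhaustive search finds them in time $2^{o(n)}$. All other operations take time polynomial in $n$.

\subsection{Avoiding Crowded Clouds}

For $\gamma\in\Gamma$, call $x+\gamma\omega(p)$ the \emph{$\gamma$-position} of a pair $(x,p)\in W\times\mathbb L^2$. Put $L=2^{0.6\ell}$.

\begin{proposition}
Let $\mathcal E\subseteq W\times\mathbb L^2$ have at most $K$ elements. Each element can be given a mark in $\Gamma$ so that, for every $\gamma$, at most $L$ elements with mark different from $\gamma$ share any one $\gamma$-position.
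\label{prop:marks}
\end{proposition}

\begin{IEEEproof}
For $\gamma\neq\gamma'$, consider the Cayley multigraph on $W$ with the $2^\ell$ generators $(\gamma'-\gamma)\omega(p)$. Its nontrivial eigenvalues have the form
\[
\sum_{a,y\in\mathbb L}(-1)^{\mathrm{Tr}(af(y))}=2^{\ell/2}\,|\{y:f(y)=0\}|,
\]
where $f$ is a nonzero polynomial of degree less than $n'$. They therefore lie in $[0,n2^{\ell/2}]$. The expander mixing lemma~\cite{hlw} gives, for $H,H'\subseteq W$,
\begin{equation}
\big|\{(z,p):z\in H,\ z+(\gamma'-\gamma)\omega(p)\in H'\}\big|
\leq\frac{2^\ell|H||H'|}{|W|}+n2^{\ell/2}\sqrt{|H||H'|}.
\label{eq:mixing}
\end{equation}

Let $\mathcal E'\subseteq\mathcal E$ be nonempty. Call $\gamma$ \emph{crowded} for an element of $\mathcal E'$ if more than $L$ elements of $\mathcal E'$ have its $\gamma$-position. We claim that some element has at most one crowded $\gamma$.

Otherwise two values $\gamma\neq\gamma'$ are both crowded for at least $|\mathcal E'|/|\Gamma|^2$ elements. Let $H$ and $H'$ be the sets of $\gamma$-positions and $\gamma'$-positions of these elements. Both have size at most $|\mathcal E'|/L\leq K$. An element $(x,p)$ is determined by $p$ and its $\gamma$-position, so~(\ref{eq:mixing}) gives
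\[
\frac{|\mathcal E'|}{|\Gamma|^2}\leq\frac{|\mathcal E'|}{L}\big(1+n2^{\ell/2}\big).
\]
This is false for large $n$, because $\ell=\Theta(\Delta)$ and $n\leq2^{\sqrt\Delta}$. The claim follows.

Starting from $\mathcal E$, repeatedly remove an element that has at most one crowded $\gamma$ in the remaining set. Mark it with that $\gamma$, or arbitrarily if there is none. Among the elements with a given $\gamma$-position and a mark different from $\gamma$, consider the first one removed. All the others were still present at that time, and $\gamma$ was not crowded for it. So there are at most $L$ of them.
\end{IEEEproof}

\subsection{Expansion}

Let $S$ be a set of at most $K$ left vertices. We discard pairs consisting of a vertex of $S$ and a seed, in three steps. Each step discards at most $\epsilon D|S|/3$ pairs, and the remaining pairs will have distinct neighbors.

\emph{Step 1.} For each $\mu$ and each choice of the entries of $\boldsymbol\gamma$ other than $\gamma_\mu$, apply Proposition~\ref{prop:marks} to the image of $S$ under
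\[
(v,x)\mapsto\Big(x+\sum_{\mu'\neq\mu}\gamma_{\mu'}\,\omega(\bar p_{\mu'}(v)),\ \bar p_\mu(v)\Big).
\]
The $\gamma_\mu$-position of the image is the cloud of $(v,x)$. Discard a pair if, for some $\mu$, the entry $\gamma_\mu$ equals the mark of the image. Each vertex loses at most a fraction $J/|\Gamma|\leq\epsilon/3$ of its seeds, and the decision does not depend on $\mathbf i$ or $\delta$. For every $\boldsymbol\gamma$, each $\bar p_\mu$ now takes at most $L$ values on the survivors in any one cloud.

\emph{Step 2.} Fix $\boldsymbol\gamma$ and a cloud. A vertex in this cloud is determined by $v$. Let $T_j\subseteq\F^m$ be the set of components $v_j$ of the survivors. By Proposition~\ref{prop:probes}, $T_j$ contains no stopping set. We can therefore empty $T_j$ by repeatedly removing a point that is alone, among the remaining points, on its line of some ruling $\xi_i$. Give that point the color $i$. In the resulting coloring $\chi_j$ of $T_j$, no line of $\xi_i$ contains two points of color $i$.

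Discard a pair if $i_j\neq\chi_j(v_j)$ for all $j$. For each survivor this happens for a fraction $(1-1/r)^A\leq\epsilon/3$ of the choices of $\mathbf i$. For each $j$, an $\mathbf i$-line contains at most one survivor of this cloud with $\chi_j(v_j)=i_j$. So at most $A$ survivors remain in any one cloud and $\mathbf i$-line.

\emph{Step 3.} Fix $\boldsymbol\gamma$ and $\mathbf i$. Two survivors in the same cloud and on the same line have different pairs $(\tau',\tau'')$. They therefore agree in $\tau'+\delta\tau''$ for at most one $\delta$. Discard every pair involved in such an agreement. Each survivor loses at most a fraction $A/|\Sigma|\leq\epsilon/3$ of the choices of $\delta$.

At least $(1-\epsilon)D|S|$ pairs remain, and their neighbors are distinct. This proves the theorem.

\begin{thebibliography}{99}

\bibitem{berrou} C.~Berrou, A.~Glavieux, and P.~Thitimajshima, ``Near Shannon limit error-correcting coding and decoding: Turbo-codes,'' in \emph{Proc. ICC}, 1993.

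\bibitem{dolinar} S.~Dolinar and D.~Divsalar, ``Weight distributions for turbo codes using random and nonrandom permutations,'' TDA Progress Report 42-122, 1995.

\bibitem{crozier} S.~Crozier and P.~Guinand, ``High-performance low-memory interleaver banks for turbo-codes,'' in \emph{Proc. IEEE VTC}, Fall 2001.

\bibitem{sun} J.~Sun and O.~Y. Takeshita, ``Interleavers for turbo codes using permutation polynomials over integer rings,'' \emph{IEEE Trans. Inf. Theory}, vol.~51, 2005.

\bibitem{tak} O.~Y. Takeshita, ``Permutation polynomial interleavers: An algebraic-geometric perspective,'' arXiv:cs/0601048, 2006.

\bibitem{breiling} M.~Breiling, ``A logarithmic upper bound on the minimum distance of turbo codes,'' \emph{IEEE Trans. Inf. Theory}, vol.~50, 2004.

\bibitem{divsalar} D.~Divsalar and F.~Pollara, ``Multiple turbo codes for deep-space communications,'' TDA Progress Report 42-121, 1995.

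\bibitem{ku} N.~Kahale and R.~Urbanke, ``On the minimum distance of parallel and serially concatenated codes,'' in \emph{Proc. ISIT}, 1998.

\bibitem{bms} L.~Bazzi, M.~Mahdian, and D.~A. Spielman, ``The minimum distance of turbo-like codes,'' \emph{IEEE Trans. Inf. Theory}, vol.~55, 2009.

\bibitem{he} C.~He, M.~Lentmaier, D.~J. Costello, Jr., and K.~Sh. Zigangirov, ``Joint permutor analysis and design for multiple turbo codes,'' \emph{IEEE Trans. Inf. Theory}, vol.~52, 2006.

\bibitem{tlz} D.~V. Truhachev, M.~Lentmaier, and K.~Sh. Zigangirov, ``Some results concerning design and decoding of turbo-codes,'' \emph{Probl. Inf. Transm.}, vol.~37, 2001.

\bibitem{gm} V.~Guruswami and W.~Machmouchi, ``Explicit interleavers for a repeat accumulate accumulate (RAA) code construction,'' in \emph{Proc. ISIT}, 2008.

\bibitem{ss} M.~Sipser and D.~A. Spielman, ``Expander codes,'' \emph{IEEE Trans. Inf. Theory}, vol.~42, 1996.

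\bibitem{crvw} M.~Capalbo, O.~Reingold, S.~Vadhan, and A.~Wigderson, ``Randomness conductors and constant-degree lossless expanders,'' in \emph{Proc. STOC}, 2002.

\bibitem{gol} L.~Golowich, ``New explicit constant-degree lossless expanders,'' in \emph{Proc. SODA}, 2024.

\bibitem{crt} I.~Cohen, R.~Roth, and A.~Ta-Shma, ``HDX condensers,'' in \emph{Proc. FOCS}, 2023.

\bibitem{hlmrz} J.-T. Hsieh, A.~Lubotzky, S.~Mohanty, A.~Reiner, and R.~Y. Zhang, ``Explicit lossless vertex expanders,'' in \emph{Proc. FOCS}, 2025.

\bibitem{guv} V.~Guruswami, C.~Umans, and S.~Vadhan, ``Unbalanced expanders and randomness extractors from Parvaresh--Vardy codes,'' \emph{J. ACM}, vol.~56, 2009.

\bibitem{ak} B.~Applebaum and E.~Kachlon, ``Sampling graphs without forbidden subgraphs and unbalanced expanders with negligible error,'' in \emph{Proc. FOCS}, 2019.

\bibitem{tanner} R.~M. Tanner, ``A recursive approach to low complexity codes,'' \emph{IEEE Trans. Inf. Theory}, vol.~27, 1981.

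\bibitem{margulis} G.~A. Margulis, ``Explicit constructions of graphs without short cycles and low density codes,'' \emph{Combinatorica}, vol.~2, 1982.

\bibitem{gr} V.~Guruswami and A.~Rudra, ``Explicit codes achieving list decoding capacity: Error-correction with optimal redundancy,'' \emph{IEEE Trans. Inf. Theory}, vol.~54, 2008.

\bibitem{zuck} D.~Zuckerman, ``Linear degree extractors and the inapproximability of Max Clique and Chromatic Number,'' \emph{Theory of Computing}, vol.~3, 2007.

\bibitem{bkssw} B.~Barak, G.~Kindler, R.~Shaltiel, B.~Sudakov, and A.~Wigderson, ``Simulating independence: New constructions of condensers, Ramsey graphs, dispersers, and extractors,'' in \emph{Proc. STOC}, 2005.

\bibitem{dw} Z.~Dvir and A.~Wigderson, ``Kakeya sets, new mergers and old extractors,'' in \emph{Proc. FOCS}, 2008.

\bibitem{shoup} V.~Shoup, ``New algorithms for finding irreducible polynomials over finite fields,'' \emph{Math. Comp.}, vol.~54, 1990.

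\bibitem{di} C.~Di, D.~Proietti, I.~E. Telatar, T.~J. Richardson, and R.~L. Urbanke, ``Finite-length analysis of low-density parity-check codes on the binary erasure channel,'' \emph{IEEE Trans. Inf. Theory}, vol.~48, 2002.

\bibitem{djm} D.~Divsalar, H.~Jin, and R.~J. McEliece, ``Coding theorems for `turbo-like' codes,'' in \emph{Proc. Allerton Conf.}, 1998.

\bibitem{sdz} S.~Stevens and F.~de Zeeuw, ``An improved point-line incidence bound over arbitrary fields,'' \emph{Bull. London Math. Soc.}, vol.~49, 2017; arXiv:1609.06284.

\bibitem{aghp} N.~Alon, O.~Goldreich, J.~H{\aa}stad, and R.~Peralta, ``Simple constructions of almost $k$-wise independent random variables,'' \emph{Random Structures and Algorithms}, vol.~3, 1992.

\bibitem{hlw} S.~Hoory, N.~Linial, and A.~Wigderson, ``Expander graphs and their applications,'' \emph{Bull. Amer. Math. Soc.}, vol.~43, 2006.

\end{thebibliography}

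\end{document}
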